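\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Nondivergence equations under a Ricci bound]{Harnack inequalities and Liouville type theorems for $a^{ij}\nabla_i\nabla_ju=0$ under a Ricci curvature bound: the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

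\begin{abstract}
Cabr\'e proved the Krylov--Safonov Harnack inequality on manifolds with nonnegative sectional curvature. We show that it is false under nonnegative Ricci curvature. There is a complete Ricci-flat four-manifold on which a smooth uniformly elliptic equation $a^{ij}\nabla_i\nabla_ju=0$ has a nonconstant bounded solution, and on which the Cheng--Yau gradient estimate fails for Pucci's equation. In the other direction, we prove the Harnack inequality under a lower Ricci bound alone, with no noncollapsing assumption, whenever the Cordes constant of the coefficients is less than $1$. The counterexamples have Cordes constant arbitrarily close to $1$, so this threshold is sharp in every dimension $n\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Harnack inequalities and gradient estimates relate the curvature of a manifold to the behaviour of solutions of elliptic equations on it. The model results, Yau's Liouville theorem \cite{Yau} and the Cheng--Yau estimate \cite{CY} for harmonic functions, need only a lower bound for the Ricci curvature. For other equations the first proofs often needed the sectional curvature, and much work has gone into removing that hypothesis.

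This paper concerns the uniformly elliptic equation in nondivergence form
\begin{equation}\label{eq}
a^{ij}(x)\nabla_i\nabla_ju=0,\qquad \lambda g\le a\le\Lambda g,
\end{equation}
on a complete Riemannian manifold $(M^n,g)$. Nonlinear equations such as Pucci's equation can be written in this form.

For equations with a divergence structure, a Ricci bound has repeatedly turned out to be enough. Saloff-Coste \cite{SC} proved this for all linear uniformly elliptic operators in divergence form. For $p$-harmonic functions, Wang and Zhang \cite{WZ} removed the sectional curvature assumption of Kotschwar and Ni \cite{KN}. For $\Delta_pu=|\nabla u|^q$, Han, He and Wang \cite{HHW} removed that of Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron \cite{BGV}. Results in the same spirit are known for minimal graphs \cite{Ding} and for the $L^2$ Michael--Simon inequality \cite{Deng}. As explained in \cite{HHW}, sectional curvature enters the maximum principle method through barrier functions, which integral methods avoid. This raises the question whether the sectional curvature hypothesis of the maximum principle method is ever really necessary.

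Equation \eqref{eq} is the basic test case. In $\R^n$ its Harnack inequality is due to Krylov and Safonov \cite{KS}. Cabr\'e \cite{Ca} extended it to manifolds with nonnegative sectional curvature. Kim \cite{Kim} weakened this to a comparison hypothesis for the operator applied to distance functions. Negative lower bounds for the sectional curvature were treated in \cite{WaZh}, and parabolic equations in \cite{KKL}. For a general operator \eqref{eq}, all these results use information on the Hessian of the distance function that a Ricci bound does not provide. To our knowledge it has not been known whether the Krylov--Safonov theorem holds under $\ric\ge0$.

We show that it does not, and we find the threshold at which it fails. With $|\cdot|$ denoting the Hilbert--Schmidt norm, the \emph{Cordes constant} of $a$ is
\[
\theta(a)=\sup_M\,\min_{t>0}|ta-g|=\sup_M\Big(n-\frac{(\tr a)^2}{|a|^2}\Big)^{1/2}.
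\]
The inequality $\theta(a)<1$ is the classical condition of Cordes \cite{Co}. Every solution of \eqref{eq} satisfies $|\Delta u|\le\theta(a)|\nabla^2u|$, so the positive result can be stated without coefficients.

\begin{thm}\label{t1}
Let $(M^n,g)$, $n\ge2$, be a complete Riemannian manifold with $\ric\ge-(n-1)\kappa g$, $\kappa\ge0$. Let $0\le\theta<1$ and $\beta\ge0$. If $u\in C^2(B_{2R}(o))$ is nonnegative and
\begin{equation}\label{cordes}
|\Delta u|\le\theta|\nabla^2u|+\beta|\nabla u|,
\end{equation}
then
\[
\sup_{B_R(o)}u\le e^{C(1+(\sqrt\kappa+\beta)R)}\inf_{B_R(o)}u,\qquad C=C(n,\theta).
\]
\end{thm}

\begin{rem}\label{r1}
No volume lower bound and no regularity of the coefficients is assumed. In particular, Theorem \ref{t1} applies to $C^2$ solutions of the following equations.
\begin{itemize}
\item Equation \eqref{eq} with $\theta(a)<1$, also with a Hamilton--Jacobi term bounded by a multiple of $|\nabla u|$.
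\item Fully nonlinear equations $F(x,\nabla^2u)=0$ with $|F(x,H)-\tr H|\le\theta|H|$.
\end{itemize}
\end{rem}

\begin{cor}\label{c1}
Let $M$, $\theta$, $\beta$ be as in Theorem \ref{t1}. There are $\alpha\in(0,1)$ and $C$, depending only on $n$ and $\theta$, such that every $C^2$ solution of \eqref{cordes} in $B_R(o)$, with $(\sqrt\kappa+\beta)R\le1$, satisfies
\[
\osc_{B_r(o)}u\le C(r/R)^\alpha\osc_{B_R(o)}u,\qquad 0<r\le R.
\]
If $\kappa=\beta=0$, every solution on $M$ that is bounded below is constant.
\end{cor}

Beyond the Cordes condition these conclusions break down, even when $\ric=0$. Write $\mathcal M^-_{\lambda,\Lambda}(H)=\min\{\la a,H\ra:\lambda g\le a\le\Lambda g\}$ for Pucci's operator.

\begin{thm}\label{t2}
There is a complete Ricci-flat manifold $(M^4,g)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\sigma\in(0,\frac1{12}]$ there is a smooth symmetric tensor $a$ with
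\begin{equation}\label{class}
|a-g|\le1+\sigma,\qquad (\tfrac13-\sigma)g\le a\le(\tfrac43+\sigma)g,
\end{equation}
such that $a^{ij}\nabla_i\nabla_ju=0$ has a nonconstant bounded smooth solution on $M$.
\item[(ii)] If $\Lambda/\lambda>4$, then $\mathcal M^-_{\lambda,\Lambda}(\nabla^2u)=0$ has a $C^2$ solution outside a compact set with
\[
0<u(x)\le Ce^{-c\,d(o,x)^\varepsilon}
\]
for some $C,c,\varepsilon>0$.
\end{enumerate}
\end{thm}

\begin{rem}
A scale-invariant Harnack inequality, or a Cheng--Yau estimate $|\nabla\log u|\le C/R$, would give a polynomial lower bound for $u$ along a ray. So by (ii) both fail for Pucci's equation, which is concave, rotation invariant and independent of $x$.
\end{rem}

Taking products with $\R^{n-4}$ gives the following dichotomy.

\begin{cor}\label{c2}
Let $n\ge4$. If $\theta<1$, the Harnack inequality and the Liouville theorem hold for every equation \eqref{eq} with $\theta(a)\le\theta$ on every complete $n$-manifold with $\ric\ge0$. If $\theta>1$, both fail for some equation \eqref{eq} with smooth coefficients and $\theta(a)\le\theta$ on a complete Ricci-flat $n$-manifold.
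\end{cor}

\begin{rem}
In dimension two every uniformly elliptic operator has $\theta(a)<1$. We do not settle the endpoint $\theta(a)=1$, nor the range $\theta(a)\ge1$ in dimension three. The manifold in Theorem \ref{t2} does not have Euclidean volume growth, and we do not know whether that extra assumption restores the Harnack inequality.
\end{rem}

Let us describe the proofs. It is classical that the Cordes condition and the integrated Bochner formula give $W^{2,2}$ estimates; see \cite{MPS}, and \cite{BV} for the $p$-Laplacian under Ricci bounds. In high dimensions these estimates do not even bound a solution. We apply them instead to a resolvent that dominates a given subsolution. This replaces the Caccioppoli inequality and allows De Giorgi iteration. To propagate positivity without barriers, we pass to a limit space and blow it up repeatedly near the set where positivity fails, until it becomes Euclidean. Iterated blow-ups of this kind go back to \cite{CC2,GMR}.

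The manifold in Theorem \ref{t2} is a Gibbons--Hawking space \cite{GH} with infinitely many centres, of the kind introduced in \cite{AKL}. Near each centre we use radial coefficients of Gilbarg--Serrin type \cite{GS}, which attract the associated diffusion to the centre. There the curvature pushes it in any prescribed direction. Heuristically, the equation acquires at large scales a Hamilton--Jacobi term $K(x)|\nabla u|$ with $|x|K(x)\to\infty$. The proof consists of an explicit subsolution.

Section \ref{s2} collects notation and known results. Theorem \ref{t1} is proved in Section \ref{s3}, and Theorem \ref{t2} in Section \ref{s4}.

\section{Preliminaries}\label{s2}

Manifolds are connected, complete and without boundary. We write $|E|$ for the volume of a set $E$ and $\fint$ for averages. In this section and the next, $M$ has dimension $n$, $\ric\ge-(n-1)\kappa g$, and $\theta<1$ is fixed. The constants $C,c>0$ depend only on $n$ and $\theta$. We use the Bishop--Gromov inequality freely.

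\begin{defn}
An operator $Lu=\la a,\nabla^2u\ra+\la b,\nabla u\ra$ is \emph{admissible} if $a$ and $b$ are smooth, $|a-g|\le\theta$ and $|b|\le\beta$.
\end{defn}

An admissible operator satisfies $(1-\theta)g\le a\le2g$. The next lemma reduces Theorem \ref{t1} to such operators.

\begin{lem}\label{approx}
Let $D\subset M$ be a bounded smooth domain with $\partial D\ne\emptyset$. Let $u$ be a positive $C^2$ solution of \eqref{cordes} near $\overline D$. Then $u$ is a uniform limit on $D$ of positive solutions of equations $L_\epsilon u_\epsilon=0$ with $L_\epsilon$ admissible.
\end{lem}

\begin{proof}
By \eqref{cordes}, at each point $x$ there are $a,b$ with $|a-g|\le\theta$, $|b|\le\beta$ and $Lu(x)=0$. Extend them to be constant in a local orthonormal frame, and glue by a fine partition of unity. The constraints are convex, so this gives an admissible $L_\epsilon$ with $|L_\epsilon u|\le\epsilon$ on $\overline D$.

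Solve $L_\epsilon u_\epsilon=0$ in $D$ with $u_\epsilon=u$ on $\partial D$. Then $u_\epsilon>0$. Since $\partial D\neq\emptyset$, there is a smooth $\psi\ge0$ without critical points on $\overline D$. For large $N$ we have $Le^{N\psi}\ge1$ for all admissible $L$. The maximum principle gives $|u-u_\epsilon|\le\epsilon\max e^{N\psi}$.
\end{proof}

Put $\chi=n/(n-2)$ if $n\ge3$, and $\chi=2$ if $n=2$.

\begin{lem}[Saloff-Coste \cite{SC}, Buser \cite{Bu}]\label{sob}
Let $B=B_1(x)$ and $\kappa\le1$. For $\psi\in W^{1,2}_0(B)$ and $v\in W^{1,2}(B)$,
\[
\Big(\fint_B|\psi|^{2\chi}\Big)^{1/\chi}\le C\fint_B(|\nabla\psi|^2+\psi^2),\qquad
\int_B\Big|v-\fint_Bv\Big|^2\le C\int_B|\nabla v|^2 .
\]
\end{lem}

Convergence of spaces means pointed measured Gromov--Hausdorff convergence, with measures normalized by constant factors. We use the following facts.

\begin{lem}[\cite{GMS,Gi}]\label{rcd}
A sequence of pointed $\RCD(0,N)$ spaces subconverges to an $\RCD(0,N)$ space. A sequence of pointed $n$-manifolds with $\kappa_j\to0$ subconverges to an $\RCD(0,n)$ space. These spaces are proper, geodesic and doubling. An $\RCD(0,N)$ space that contains a line is isomorphic, as a metric measure space, to $\R\times Y$. Here $Y$ is an $\RCD(0,N-1)$ space if $N\ge2$, and a point if $N<2$.
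\end{lem}

\begin{lem}[Cheeger--Colding \cite{CC}; see also {\cite[\S1]{CN}}]\label{split}
Let $(M_j^n,x_j)\to(\R^k,0)$ with $\kappa_j\to0$, and let $T>0$. For large $j$ there are harmonic maps $h=h_j:B_T(x_j)\to\R^k$ with uniformly bounded gradients such that
\[
\sup_{B_T(x_j)}\big||h|-d(x_j,\cdot)\big|\to0,\qquad
\fint_{B_T(x_j)}\Big(|\nabla^2h|^2+\sum_{i,l}|\la\nabla h^i,\nabla h^l\ra-\delta_{il}|^2\Big)\to0 .
\]
\end{lem}

\section{Harnack inequality under the Cordes condition}\label{s3}

The proof of Theorem \ref{t1} has four parts. We first prove an integral inequality, and then deduce a local bound for subsolutions. Next we show that positivity of a supersolution spreads from a ball to the doubled ball. Finally we combine these facts. Throughout, $L$ is admissible.

\subsection{An integral inequality}

\begin{lem}\label{resolvent}
Let $N^n$ be a closed Riemannian manifold. Let $\omega>0$ be a Lipschitz function with $|\nabla\omega|\le1$ and $\omega^2\ric\ge-2n\,g$. Suppose that $|a-g|\le\theta$ and $\omega|b|\le2$. Then there is $\mu=\mu(n,\theta)>0$ such that
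\[
\|z\|_2+\|\omega\nabla z\|_2\le C\|\mu z-\omega^2Lz\|_2\qquad\text{for all }z\in C^2(N).
\]
\end{lem}

\begin{proof}
By approximation we may take $z$ smooth. Put $X=\|\omega^2\Delta z\|_2$, $Y=\|\omega^2\nabla^2z\|_2$ and $Z=\|\omega\nabla z\|_2$. Multiply Bochner's formula
\[
\operatorname{div}\big(\nabla_{\nabla z}\nabla z-\Delta z\,\nabla z\big)=|\nabla^2z|^2-(\Delta z)^2+\ric(\nabla z,\nabla z)
\]
by $\omega^4$ and integrate. This gives $Y^2\le X^2+2nZ^2+4(X+Y)Z$. Hence $Y\le X+(2+\sqrt{2n+4})Z$, and
\begin{equation}\label{pert}
\|\omega^2(L-\Delta)z\|_2\le\theta Y+2Z\le\theta X+C_1Z,\qquad C_1=4+\sqrt{2n+4}.
\end{equation}
Let $h_0=\mu z-\omega^2\Delta z$. Integration by parts and Young's inequality give
\begin{align*}
\|h_0\|_2^2&=\mu^2\|z\|_2^2+X^2+2\mu Z^2+4\mu\int\omega z\la\nabla\omega,\nabla z\ra\\
&\ge(\mu^2-4\mu)\|z\|_2^2+X^2+\mu Z^2 .
\end{align*}
Choose $\mu\ge5$ with $C_1\mu^{-1/2}\le(1-\theta)/2$. Then the right side of \eqref{pert} is at most $\frac{1+\theta}2\|h_0\|_2$. Therefore $\|h_0\|_2\le\frac2{1-\theta}\|\mu z-\omega^2Lz\|_2$. Since $\|z\|_2\le\|h_0\|_2$ and $Z\le\|h_0\|_2$, the lemma follows.
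\end{proof}

\begin{lem}\label{cacc}
Let $\kappa,\beta\le1$ and $0<\rho\le1$. Put $B_\rho=B_\rho(x)$ and $\eta=(\rho-d(x,\cdot))_+$, and normalize the measure so that $|B_1|=1$. Let $u$ be $C^2$ near $\overline{B_\rho}$.
\begin{enumerate}
\item[(a)] If $Lu=0$ in $B_\rho$, then $\|\eta\nabla u\|_2\le C\|u\|_{L^2(B_\rho)}$.
\item[(b)] If $f\ge0$ is Lipschitz and $Lu\ge-f$ on $B_\rho\cap\{u>0\}$, then
\[
\|\eta u_+\|_{2\chi}\le C\big(\|u_+\|_{L^2(B_\rho)}+\|f\|_{L^2(B_\rho)}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Embed a neighbourhood of $\overline{B_\rho}$ isometrically in a closed $n$-manifold $N$, and extend $L$ to an admissible operator on $N$. Let $\tilde u=\zeta u$, where $0\le\zeta\le1$ is a smooth cut-off function equal to $1$ near $\overline{B_\rho}$. Put $\omega=(\eta^2+\epsilon^2)^{1/2}$. Outside $B_\rho$ we have $\omega=\epsilon$. So Lemma \ref{resolvent} applies for all small $\epsilon$, whatever the curvature of $N$ is there.

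In case (a) we have $\omega^2L\tilde u=\epsilon^2L\tilde u$. Apply Lemma \ref{resolvent} to $\tilde u$, let $\epsilon\to0$, and then shrink the support of $\zeta$ to $\overline{B_\rho}$.

In case (b), Schauder theory gives a solution $z\in C^2(N)$ of
\[
\mu z-\omega^2Lz=h:=\mu\tilde u_++\eta^2f+\epsilon^2\max_N|L\tilde u| .
\]
Since $h\ge0$, we have $z\ge0$. On $\{\tilde u>0\}$ we have $\mu\tilde u-\omega^2L\tilde u\le h$. Hence $\tilde u-z$ has no positive maximum, and $\tilde u_+\le z$. By Lemmas \ref{sob} and \ref{resolvent},
\[
\|\eta u_+\|_{2\chi}\le\|\eta z\|_{2\chi}\le C(\|\omega\nabla z\|_2+\|z\|_2)\le C\|h\|_2 .
\]
Pass to the limit as in case (a).
\end{proof}

\subsection{$L^\infty$-bound of subsolutions in a geodesic ball}

\begin{lem}\label{locmax}
If $(\sqrt\kappa+\beta)r\le1$ and $Lu\ge0$ near $\overline{B_r(x)}$, then
\[
\sup_{B_{r/2}(x)}u\le C\Big(\fint_{B_r(x)}u_+^2\Big)^{1/2}.
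\]
\end{lem}

\begin{proof}
Scale to $r=1$ and normalize $|B_1|=1$. For $k>0$ put
\[
k_j=k(1-2^{-j}),\qquad\rho_j=\tfrac12+2^{-j-1},\qquad Y_j=\|(u-k_j)_+\|_{L^2(B_{\rho_j})}.
\]
Lemma \ref{cacc}(b) gives $\|(u-k_{j+1})_+\|_{L^{2\chi}(B_{\rho_{j+1}})}\le C2^jY_j$. Moreover $|\{u>k_{j+1}\}\cap B_{\rho_j}|\le(2^{j+1}Y_j/k)^2$. By H\"older's inequality,
\[
Y_{j+1}\le C4^jY_j\,(Y_j/k)^{1-1/\chi}.
\]
Thus $Y_j\to0$ whenever $Y_0\le ck$, and then $u\le k$ on $B_{1/2}$.
\end{proof}

\subsection{Propagation of positivity}

We begin with almost Euclidean balls. There the classical barrier works up to an error that is small in $L^2$.

\begin{lem}\label{eucl}
Let $(M_j,x_j)$ converge to $(\R^k,0)$ with a multiple of Lebesgue measure, where $k\ge1$. Let $\kappa_j,\beta_j\to0$ and $R_j\to\infty$. Suppose that $u_j\ge0$ and $L_ju_j\le0$ in $B_{R_j}(x_j)$, and that $u_j\ge1$ on $B_{1/2}(x_j)$. Then
\[
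\liminf_{j\to\infty}\ \inf_{B_2(x_j)}u_j>0 .
\]
\end{lem}

\begin{proof}
We omit the index $j$, and balls are centred at $x_j$. Let $T\ge10$ be a constant to be chosen. Take $h$ from Lemma \ref{split} on $B_{2T}$. For large $j$ we have $||h|-d(x_j,\cdot)|\le\frac14$. Put
\[
\alpha=\frac{16n}{1-\theta},\qquad v=e^{-\alpha|h|^2}-e^{-16\alpha}-u .
\]
The set $\{v>0\}$ lies in $\{\frac14\le|h|\le4\}\subset B_5$. With $\xi=\sum h^i\nabla h^i$,
\[
Le^{-\alpha|h|^2}=e^{-\alpha|h|^2}\Big(4\alpha^2a(\xi,\xi)-2\alpha\sum_ia(\nabla h^i,\nabla h^i)-2\alpha\sum_ih^iLh^i\Big).
\]
If the $\nabla h^i$ are orthonormal and $|h|\ge\frac14$, the first two terms in the bracket add up to at least $\frac14\alpha^2(1-\theta)-4\alpha k\ge0$. Hence on $\{v>0\}$,
\[
Lv\ge-f,\qquad f=C\Big(\sum_{i,l}|\la\nabla h^i,\nabla h^l\ra-\delta_{il}|+|\nabla^2h|+\beta_j|\nabla h|\Big).
\]
Use norms normalized on $B_T$. Then $\|f\|_2\to0$. H\"older's inequality and Lemma \ref{cacc}(b), rescaled to $B_T$, give
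\[
\|v_+\|_2\le C\Big(\frac{|B_5|}{|B_T|}\Big)^{\frac12-\frac1{2\chi}}\big(\|v_+\|_2+T^2\|f\|_2\big).
\]
Since $|B_5|/|B_T|\to(5/T)^k$, we can fix $T=T(n,\theta)$ so that the first term on the right is absorbed. Thus $\|v_+\|_2\to0$.

On $B_3$ we have $v\ge m-u$, where $m=e^{-\alpha(13/4)^2}-e^{-16\alpha}>0$. Apply Lemma \ref{locmax} to $m-u$ on the balls $B_1(y)$ with $y\in B_2$. It gives $u\ge m/2$ on $B_2$ for large $j$.
\end{proof}

The next lemma finds an almost Euclidean ball next to any sufficiently thick closed set.

\begin{lem}\label{blow}
Let $(X,d,\mm)$ be an $\RCD(0,n)$ space, and let $A$ be closed with $\emptyset\ne A\ne X$. Suppose that for some $c_0>0$,
\begin{equation}\label{fat}
\mm\big(A\cap\overline{B_r(z)}\big)\ge c_0\,\mm(B_r(z))\qquad\text{for all }z\in A,\ r>0 .
\end{equation}
Then there are points $x_i\in X\setminus A$ such that, with $r_i=d(x_i,A)$, the spaces $(X,r_i^{-1}d,x_i)$ converge to $\R^k$ with a multiple of Lebesgue measure, for some $k\ge1$.
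\end{lem}

\begin{proof}
Let $\mathcal T$ be the class of all limits $(X',A',x')$ of $(X,r_i^{-1}d,A,x_i)$ with $x_i\notin A$ and $r_i=d(x_i,A)$. Here the sets converge in the local Hausdorff sense. In each such limit $d(x',A')=1$, and \eqref{fat} persists. By a diagonal argument, applying the same operation to a member of $\mathcal T$ gives a member of $\mathcal T$.

Choose a member with $X'=\R^k\times Y$, where $Y$ is a point or an $\RCD(0,n-k)$ space, and $k\le n$ is as large as possible. We claim that $Y$ is a point. This proves the lemma, because $X'$ is not a point.

Suppose that $Y$ is not a point. By \eqref{fat}, $A'$ has positive measure, so it has a Lebesgue density point $z\in A'$. The set $X'\setminus A'$ is open and nonempty, and $Y$ has no isolated points. So there is $y\notin A'$ whose $Y$-component differs from that of $z$. Let $\gamma:[0,l]\to X'$ be a unit speed minimizing geodesic from $y$ to $z$, and let $t_*>0$ be the first time it meets $A'$. Take $t_i\uparrow t_*$ and put $s_i=d(\gamma(t_i),A')>0$. Then
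\begin{equation}\label{interior}
s_i/\min\{t_i,\,l-t_i\}\to0 .
\end{equation}
This is clear if $t_*<l$. If $t_*=l$, the ball $B_{s_i}(\gamma(t_i))$ lies in $B_{2(l-t_i)}(z)\setminus A'$. Then \eqref{interior} follows from doubling and the choice of $z$.

Rescale $X'$ at $\gamma(t_i)$ by $s_i^{-1}$ and pass to a limit. We obtain a member $\R^k\times Y'$ of $\mathcal T$. The projection of $\gamma$ to $Y$ is a minimizing geodesic with constant nonzero speed. By \eqref{interior} it converges to a line in $Y'$. So $Y'$ splits off a factor $\R$ by Lemma \ref{rcd}, which contradicts the maximality of $k$.
\end{proof}

\begin{prop}\label{double}
There is $K=K(n,\theta)\ge4$ with the following property. If $(\sqrt\kappa+\beta)Kr\le1$, and $u\ge0$ satisfies $Lu\le0$ in $B_{Kr}(x)$, then
\[
\inf_{B_{2r}(x)}u\ge K^{-1}\inf_{B_r(x)}u .
\]
\end{prop}

\begin{proof}
Suppose not. After scaling, we get $(M_j,x_j)$ with $\sqrt{\kappa_j}+\beta_j\le1/j$, and supersolutions $u_j\ge0$ on $B_j(x_j)$ with
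\[
u_j\ge1\ \text{ on }B_1(x_j),\qquad\inf_{B_2(x_j)}u_j<1/j .
\]
Along a subsequence, $(M_j,x_j)$ converges to an $\RCD(0,n)$ space $(X,d,\mm,x)$. Along a further subsequence, the epigraphs of $u_j$ converge in the sense of Kuratowski. This gives a lower semicontinuous $\underline u:X\to[0,\infty]$ with two properties:
\begin{itemize}
\item $\liminf u_j(z_j)\ge\underline u(z)$ whenever $z_j\to z$;
\item for each $z$ there are $z_j\to z$ with $u_j(z_j)\to\underline u(z)$.
\end{itemize}
The set $A=\{\underline u=0\}$ is closed and nonempty, and $x\notin A$.

We check \eqref{fat}. Let $z\in A$ and $r>0$. Choose $z_j\to z$ with $u_j(z_j)\to0$. Put $\epsilon_j=2u_j(z_j)+1/j$ and $E_j=B_r(z_j)\cap\{u_j<\epsilon_j\}$. For large $j$, Lemma \ref{locmax} applied to $\epsilon_j-u_j$ gives
\[
\epsilon_j/2\le C\epsilon_j\big(|E_j|/|B_r(z_j)|\big)^{1/2}.
\]
So $|E_j|\ge c|B_r(z_j)|$. Every limit of points of $E_j$ lies in $A\cap\overline{B_r(z)}$, and \eqref{fat} follows.

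Let $y_i$ and $r_i=d(y_i,A)$ be given by Lemma \ref{blow}. Fix $i$ and choose $y_{i,j}\in M_j$ with $y_{i,j}\to y_i$. The compact ball $\overline{B_{3r_i/4}(y_i)}$ misses $A$. So there is $m_i>0$ with $u_j\ge m_i$ on $B_{r_i/2}(y_{i,j})$ for all large $j$. On the other hand, $A$ meets $B_{2r_i}(y_i)$, so the infimum of $u_j$ over $B_{2r_i}(y_{i,j})$ tends to $0$ as $j\to\infty$.

Now choose $j=j(i)$ large enough. The manifolds $(M_j,r_i^{-2}g_j,y_{i,j})$ and the functions $u_j/m_i$ then contradict Lemma \ref{eucl}.
\end{proof}

\subsection{Proof of Theorem \ref{t1} and Corollary \ref{c1}}

\begin{proof}[Proof of Theorem \ref{t1}]
Adding a small constant, we may assume $u>0$. Let $K$ be as in Proposition \ref{double}. We first prove the following claim: if $(\sqrt\kappa+\beta)K\le1$ and $u$ solves \eqref{cordes} in $B_{3K}(o)$, then
\begin{equation}\label{local}
\sup_{B_{1/2}(o)}u\le Cu(o).
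\end{equation}
If $B_{3K}(o)=M$, then $M$ is compact and $u$ is constant by the strong maximum principle. Otherwise, by Lemma \ref{approx}, we may assume that $Lu=0$ in $B_{2K}(o)$ with $L$ admissible.

Put $N=\log_2K$. Iterating Proposition \ref{double} gives
\begin{equation}\label{power}
u(o)\ge(r/2)^N\inf_{B_r(y)}u\qquad\text{for }y\in B_1(o),\ 0<r\le1 .
\end{equation}
Let $y\in B_1(o)$ maximize $(1-d(o,y))^Nu(y)$. Put $\rho=(1-d(o,y))/2$ and normalize $u(y)=1$. Then $u\le2^N$ on $B_\rho(y)$. Lemmas \ref{locmax} and \ref{cacc}(a) give
\begin{equation}\label{two}
\fint_{B_{\rho/4}(y)}u\ge c,\qquad\rho^2\fint_{B_{\rho/2}(y)}|\nabla u|^2\le C .
\end{equation}

For $0<s\le\frac18$, take a maximal $s\rho$-separated set $\{y_i\}$ in $B_{\rho/4}(y)$. The balls $D_i=B_{s\rho}(y_i)$ cover $B_{\rho/4}(y)$, lie in $B_{\rho/2}(y)$, and have bounded overlap. Let $\bar u_i$ be the mean of $u$ on $D_i$. We use the first inequality in \eqref{two} and the bound $u\le2^N$. They show that, for some $c_1>0$ independent of $s$, the balls with $\bar u_i\ge2c_1$ have total volume at least $c|B_{\rho/4}(y)|$. The second inequality in \eqref{two} and the Poincar\'e inequality give
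\[
\sum_i\int_{D_i}|u-\bar u_i|^2\le Cs^2|B_{\rho/4}(y)| .
\]
So one ball has both $\bar u_i\ge2c_1$ and $\fint_{D_i}|u-\bar u_i|^2\le Cs^2$. Lemma \ref{locmax}, applied to $\bar u_i-u$, gives $u\ge2c_1-Cs$ on $B_{s\rho/2}(y_i)$. Fix $s$ with $Cs\le c_1$. Then \eqref{power} and the choice of $y$ give
\[
u(o)\ge c_1(s\rho/4)^N\ge c\,(2\rho)^Nu(y)\ge c\,2^{-N}\sup_{B_{1/2}(o)}u .
\]
This proves \eqref{local}.

In general, let $r^{-1}=\max\{3K/R,\ K(\sqrt\kappa+\beta)\}$. After scaling, \eqref{local} gives $u(y)\le Cu(x)$ whenever $x\in B_R(o)$ and $d(x,y)<r/2$. Any two points of $B_R(o)$ are joined through $o$ by a chain of at most $CR/r$ such steps. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem \ref{t1} to $u-\inf_{B_{2r}}u$ and to $\sup_{B_{2r}}u-u$. This gives $\osc_{B_r}u\le(1-c)\osc_{B_{2r}}u$, and iteration gives the H\"older estimate. For the Liouville theorem, apply Theorem \ref{t1} to $u-\inf_Mu$ and let $R\to\infty$.
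\end{proof}

\section{Failure of the Harnack inequality on a Ricci-flat manifold}\label{s4}

In this section $D$ and $\Delta_0$ denote the gradient and the Laplacian of $\R^3$. The symbol $o(1)$ refers to the limit $|x|\to\infty$, with all other parameters fixed.

\subsection{The manifold}

Put $\ell(x)=|x|^{2/3}\log|x|$ and $\ell_p=\ell(p)$. Fix a large absolute constant $R_*$. Let $P$ be a maximal subset of $\{|x|\ge R_*\}\subset\R^3$ such that
\[
|p-q|\ge\max\{\ell_p,\ell_q\}\qquad\text{for distinct }p,q\in P.
\]
Since $D\ell\to0$ at infinity, the following hold when $R_*$ is large.
\begin{itemize}
\item Each $x$ with $|x|\ge R_*$ satisfies $|x-p|\le2\ell_p$ for some $p\in P$.
\item The number of $p\in P$ with $|x-p|\le3\ell_p$ is bounded by an absolute constant. For these $p$ we have $\ell_p=(1+o(1))\ell(x)$.
\end{itemize}
Comparing each term with an integral over the ball of radius $\ell_q/4$ about $q$, we get
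\[
\sum_{q\in P,\ |x-q|\ge\ell_q/2}|x-q|^{-j}\le C\int_{|z|\ge R_*/2}\frac{dz}{|z|^2\log^3|z|\,|x-z|^j},\qquad j=1,2.
\]
For $j=1$ the integral is finite and is $o(1)$. For $j=2$ it is at most $C/|x|$. Therefore
\[
V(x)=1+\sum_{p\in P}\frac1{|x-p|}
\]
is harmonic on $\R^3\setminus P$. For $p\in P$ write $r=|x-p|$ and $e=(x-p)/r$. If $0<r\le\ell_p/2$, then
\begin{equation}\label{V}
V=1+\frac1r+o(1),\qquad D\log V=-\mu e+O(|x|^{-1}),\qquad\text{where }\mu:=\frac1{r^2V}.
\end{equation}

We recall the Gibbons--Hawking construction \cite{GH,AKL}. Over $\R^3\setminus P$ there is a principal $\R/4\pi\mathbb Z$-bundle with a connection form $\vartheta$ such that $d\vartheta=*dV$. Adding one point over each $p\in P$ gives a smooth four-manifold $M$. The metric
\[
g=V|dx|^2+V^{-1}\vartheta^2
\]
extends to a smooth Ricci-flat metric on $M$, and the projection $x:M\to\R^3$ is smooth. This projection is proper, and it is $1$-Lipschitz because $V\ge1$. So $M$ is complete. The fibres have length at most $4\pi$. By \eqref{V}, horizontal lifts of radial segments have length at most $C(1+|x|)$. Hence $1+d(o,\cdot)$ is comparable to $1+|x|$.

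\subsection{A pointwise inequality}

We regard functions on $\R^3$ as functions on $M$. Fix $\sigma\in(0,\frac1{12}]$, and put
\[
\cP[U]=\max\{\la a,\nabla^2U\ra:\ a\text{ satisfies \eqref{class}}\}.
\]
For $t\in[0,1]$ set
\[
\lambda_1(t)=1+\big(\tfrac13+\tfrac\sigma2\big)t,\qquad\lambda_2(t)=1-\tfrac23t,\qquad k(t)=\tfrac12\big(\lambda_1(t)-2\lambda_2(t)+1\big).
\]
Note that $k(0)=0$. In polar coordinates about $p\in P$, define
\[
\cL_tU=\lambda_1(t)\,\partial_r^2U+\lambda_2(t)\,(\Delta_0U-\partial_r^2U).
\]

\begin{lem}\label{point}
For a smooth function $U(x)$ we have $V\cP[U]\ge\Delta_0U$ on $\R^3\setminus P$. If $0<r\le\ell_p/2$, then for every $t\in[0,1]$,
\begin{equation}\label{key}
V\cP[U]\ge\cL_tU+k(t)\mu\,\partial_rU+\frac\sigma4\mu|DU|-\frac C{|x|}|DU| .
\end{equation}
\end{lem}

\begin{proof}
Let $v=\log V$. Let $e_0$ be the unit vertical vector, and let $e_1,e_2,e_3$ be the horizontal lifts of $V^{-1/2}\partial_i$. The projection is a Riemannian submersion onto $(\R^3\setminus P,V|dx|^2)$, with fibres of length $4\pi V^{-1/2}$ and curvature $*dV$. Hence, for $1\le i,j\le3$,
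\begin{align*}
V\,\nabla^2U(e_i,e_j)&=U_{ij}-\tfrac12(U_iv_j+U_jv_i)+\tfrac12\la Dv,DU\ra\delta_{ij},\\
V\,\nabla^2U(e_0,e_0)&=-\tfrac12\la Dv,DU\ra,\\
V\,\nabla^2U(e_0,e_i)&=\pm\tfrac12(Dv\times DU)_i .
\end{align*}
Taking the trace gives $V\Delta U=\Delta_0U$. The first assertion follows, since $a=g$ satisfies \eqref{class}. The last two formulas give
\begin{equation}\label{hess}
V|\nabla^2U|\ge\tfrac12|Dv||DU| .
\end{equation}

Let $a_t$ have eigenvalue $1$ on $e_0$, eigenvalue $\lambda_1(t)$ on the lift of $e$, and eigenvalue $\lambda_2(t)$ on the remaining horizontal plane. Since
\[
(\tfrac13)^2+2(\tfrac23)^2=1,
\]
we have $|a_t-g|\le1+\sigma/2$. So $a_t+E$ satisfies \eqref{class} whenever $|E|\le\sigma/2$. Thus
\[
\cP[U]\ge\la a_t,\nabla^2U\ra+\tfrac\sigma2|\nabla^2U| .
\]
The formulas above and \eqref{V} give
\[
V\la a_t,\nabla^2U\ra=\cL_tU+k(t)\mu\,\partial_rU+O(|x|^{-1}|DU|).
\]
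Together with \eqref{hess} and \eqref{V}, this proves \eqref{key}.
\end{proof}

\subsection{Construction of subsolutions}

Since $\lambda_1(1)>\frac43$, we can fix $\gamma\in(\frac12,1)$ with
\[
c_1:=\lambda_1(1)(1-\gamma)-2\lambda_2(1)>0 .
\]
It is here that $\sigma>0$ is needed to get $\gamma>\frac12$. Put $\varepsilon=(2\gamma-1)/6\in(0,\frac16)$. Then $\ell^{\gamma-2}=|x|^{2\varepsilon-1}(\log|x|)^{\gamma-2}$, so
\begin{equation}\label{scales}
|x|^{\varepsilon-1}=o(\ell^{\gamma-2}),\qquad\ell\,|x|^{\varepsilon-1}=o(1).
\end{equation}
The next proposition says that any slowly varying function without critical points becomes a strict subsolution after a small correction.

\begin{prop}\label{corr}
Let $\Phi$ be smooth on $\{|x|\ge1\}$, with $D\Phi\ne0$ and
\begin{equation}\label{slow}
|D^2\Phi|\le C|x|^{\varepsilon-1}|D\Phi| .
\end{equation}
Then there are $R_0$ and a smooth function $U(x)$ such that, on $\{|x|\ge R_0\}\subset M$,
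\[
\cP[U]>0,\qquad|U-\Phi|\le C'\ell^\gamma|D\Phi| .
\]
\end{prop}

\begin{proof}
\emph{Step 1. Definition of $U$.}
Fix a smooth nonincreasing $\varphi:\R\to[0,1]$ with $\varphi=1$ on $(-\infty,2]$ and $\varphi=0$ on $[3,\infty)$. We use parameters $s_0\in(0,\frac1{10})$, $r_0$ large and $\alpha$ small. They are chosen in this order, and $R_0$ is chosen last.

Choose a smooth $F\ge0$ on $(0,\infty)$ such that
\begin{gather*}
F(s)=s^{-3}\varphi(s)\ \text{ for }s\ge s_0,\qquad F(s)=ms^{\gamma-1}\ \text{ for }s\le s_0/2,\\
-sF'(s)\ge(1-\gamma)F(s)\ \text{ for }s\le s_0 ,
\end{gather*}
where $m>0$ depends on $s_0$. Then $F(s)\le ms^{\gamma-1}$ for all $s$, and $F(s)/s\ge s_0^{-4}$ for $s\le s_0$.

Let $t(r)=1-\varphi(1+\log r/\log r_0)$. Thus $t=0$ for $r\le r_0$ and $t=1$ for $r\ge r_0^2$, and
\[
|rt'|+|r^2t''|\le C/\log r_0 .
\]
For $p\in P$ put $\xi_p=D\Phi(p)$ and, in polar coordinates about $p$,
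\begin{align*}
\psi_p&=\varphi(10r/\ell_p)\,\frac{k(t(r))}{2\lambda_2(t(r))}\,\la\xi_p,e\ra,\\
w_p&=\alpha|\xi_p|\,\ell_p^{\gamma-1}\int_r^\infty\big(1-\varphi(\varrho/r_0^2)\big)F(\varrho/\ell_p)\,d\varrho .
\end{align*}
These functions are smooth on $\R^3$. The $\psi_p$ have disjoint supports, and $w_p$ is supported in $\{r\le3\ell_p\}$. Set
\[
U=\Phi+\sum_{p\in P}(\psi_p+w_p).
\]
By \eqref{slow} and \eqref{scales}, every $p$ that contributes at $x$ satisfies $|\xi_p-D\Phi(x)|=o(1)|D\Phi(x)|$. Since $|\psi_p|+|w_p|\le C'|\xi_p|\ell_p^\gamma$, the bound on $U-\Phi$ follows.

For $r\ge3r_0^2$ and $s=r/\ell_p$ we have
\begin{equation}\label{radial}
\partial_r^2w_p=-\alpha|\xi_p|\ell_p^{\gamma-2}F'(s),\qquad
r^{-1}\partial_rw_p=-\alpha|\xi_p|\ell_p^{\gamma-2}F(s)/s .
\end{equation}
From now on $|x|$ is large.

\emph{Step 2. Points far from the centres.}
Suppose that $|x-p|\ge s_0\ell_p$ for all $p\in P$. By \eqref{radial},
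\[
\Delta_0w_p=\alpha|\xi_p|\ell_p^{\gamma-2}\big(s^{-4}\varphi(s)-s^{-3}\varphi'(s)\big)\ge0 .
\]
For at least one $p$ we have $s\le2$, and then the bracket is at least $2^{-4}$. Next, $|D^2\psi_p|\le C|\xi_p|(s_0\ell_p)^{-2}$. By \eqref{slow} and \eqref{scales}, both $\Delta_0\Phi$ and $\sum\Delta_0\psi_p$ are $o(\ell^{\gamma-2})|D\Phi|$. Hence $V\cP[U]\ge\Delta_0U>0$.

\emph{Step 3. Points near a centre.}
Suppose that $0<r=|x-p|<s_0\ell_p$. Write $\xi=\xi_p$ and $t=t(r)$. Near $x$,
\[
U=\la\xi,x\ra+\psi_p+w_p+\mathcal R,\qquad\mathcal R=\Phi-\la\xi,x\ra+\sum_{q\ne p}w_q .
\]
For $q\ne p$ we have $|x-q|\ge\ell_q/2$, and in this range $F$ does not depend on $s_0$. So there is an absolute constant $C_0$ with
\[
|\cL_t\mathcal R|\le(C_0\alpha+o(1))|\xi|\ell_p^{\gamma-2},\qquad|D\mathcal R|=o(1)|\xi| .
\]
We now fix $s_0$ so that $c_1s_0^{-4}\ge2C_0$.

Put $\delta=1/\log r_0+m\alpha+o(1)$. Since $|D\psi_p|\le C|\xi|/r_0$ and $|Dw_p|\le m\alpha|\xi|$, we have
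\[
|DU-\xi|\le C\delta|\xi| .
\]
The function $\la\xi,e\ra$ is a first spherical harmonic. So for $r\ge r_0$,
\[
\cL_t\psi_p=-\frac{k(t)}{r^2}\la\xi,e\ra+O\Big(\frac{|\xi|}{r^2\log r_0}\Big),
\]
and $r^{-2}=(1+O(\delta))\mu$ by \eqref{V}. For $r\le r_0$, both $\cL_t\psi_p$ and $k(t)$ vanish. In both cases $\psi_p$ cancels the drift term in \eqref{key}:
\[
\big|\cL_t\psi_p+k(t)\mu\,\partial_rU\big|\le C\delta\mu|\xi| .
\]
Here $C$ is absolute. Take $r_0$ large, then $\alpha$ small, then $|x|$ large, so that $\delta$ is small compared with $\sigma$. Then \eqref{key} and \eqref{scales} give
\begin{equation}\label{main}
V\cP[U]\ge\cL_tw_p+\frac\sigma8\mu|\xi|-(C_0\alpha+o(1))|\xi|\ell_p^{\gamma-2}.
\end{equation}

If $r\ge3r_0^2$, then $t=1$. By \eqref{radial} and the properties of $F$,
\[
\cL_1w_p\ge\alpha|\xi|\ell_p^{\gamma-2}\,c_1F(s)/s\ge2C_0\alpha|\xi|\ell_p^{\gamma-2}.
\]
So the right side of \eqref{main} is positive.

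If $r\le3r_0^2$, then $\mu$ is bounded below by a positive constant depending only on $r_0$. Also $|\cL_tw_p|\le C(m,r_0)\alpha|\xi|$. Decreasing $\alpha$ once more and taking $|x|$ large, we get $V\cP[U]\ge\frac\sigma{16}\mu|\xi|>0$.

Finally, $\mu/V\to1$ as $r\to0$, and $\cP[U]$ is continuous on $M$. So $\cP[U]>0$ also at the point over $p$.
\end{proof}

\subsection{Proof of Theorem \ref{t2} and Corollary \ref{c2}}

\begin{proof}[Proof of Theorem \ref{t2}\,\textup{(i)}]
Let $\Phi^\pm=\pm x_1/|x|-|x|^{-\varepsilon}$. The gradients of the two terms are orthogonal, so
\[
\varepsilon|x|^{-1-\varepsilon}\le|D\Phi^\pm|\le C|x|^{-1},\qquad|D^2\Phi^\pm|\le C|x|^{-2}.
\]
Thus \eqref{slow} holds. Let $U^\pm$ be given by Proposition \ref{corr}. By \eqref{scales}, we can increase $R_0$ so that $|U^\pm-\Phi^\pm|\le\frac14|x|^{-\varepsilon}$ for $|x|\ge R_0$.

Put $c_*=1-\frac12R_0^{-\varepsilon}$. Then $U^\pm<1$, $\sup U^\pm=1$, and $U^\pm<c_*$ on $\{|x|=R_0\}$. The closed sets
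\[
E^\pm=\{|x|\ge R_0,\ U^\pm\ge c_*\}\subset\{|x|>R_0,\ \pm x_1>0\}
\]
are disjoint. Near each point of $E^\pm$ there is a smooth tensor $a$ that satisfies \eqref{class} and $\la a,\nabla^2U^\pm\ra>0$. The conditions \eqref{class} are convex. So a partition of unity gives a smooth $a$ on $M$, satisfying \eqref{class}, such that $L=\la a,\nabla^2\cdot\ra$ has $LU^\pm>0$ on $E^\pm$.

Define $v^\pm=(U^\pm-c_*)/(1-c_*)$ on $E^\pm$, and $v^\pm=0$ elsewhere. These functions are continuous, $v^+\le1-v^-$, and $\sup v^\pm=1$. We conclude by the usual argument for two disjoint massive sets (see \cite{Gr}). Exhaust $M$ by bounded smooth domains $\Omega_j$, and solve $Lu_j=0$ in $\Omega_j$ with $u_j=v^+$ on $\partial\Omega_j$. The maximum principle gives
\[
v^+\le u_j\le1-v^- .
\]
By interior estimates, a subsequence converges to a smooth solution $u$ on $M$ with $v^+\le u\le1-v^-$. Hence $\sup u=1$ and $\inf u=0$.
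\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}\,\textup{(ii)}]
Choose $\sigma$ with $(\frac43+\sigma)/(\frac13-\sigma)\le\Lambda/\lambda$. The function $\Phi=-e^{-|x|^\varepsilon}$ satisfies \eqref{slow}. Let $U$ be given by Proposition \ref{corr}, and put $\bar u=-U$. By \eqref{scales}, after increasing $R_0$,
\[
\mathcal M^-_{\lambda,\Lambda}(\nabla^2\bar u)<0,\qquad\tfrac12e^{-|x|^\varepsilon}\le\bar u\le2e^{-|x|^\varepsilon}\qquad\text{for }|x|\ge R_0 .
\]
Take radii $R_0<R_1<R_2<\cdots\to\infty$ whose spheres miss $P$. For $j\ge2$, solve $\mathcal M^-_{\lambda,\Lambda}(\nabla^2u_j)=0$ in $\{R_1<|x|<R_j\}$, with $u_j=\frac12e^{-R_1^\varepsilon}$ on the inner boundary and $u_j=0$ on the outer boundary.

Such solutions exist. In a local orthonormal frame the equation is a Bellman equation with smooth coefficients. By the Evans--Krylov theory \cite[Chapter 17]{GT}, it has interior $C^{2,\alpha}$ estimates and is classically solvable on coordinate balls. Perron's method then applies on bounded smooth domains.

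By the maximum principle, $0<u_j\le u_{j+1}\le\bar u$ in the interior. The limit is a $C^2$ solution on $\{|x|>R_1\}$ with $0<u\le2e^{-|x|^\varepsilon}$. Since $1+|x|$ is comparable to $1+d(o,\cdot)$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
For $\theta<1$, use Theorem \ref{t1} and Corollary \ref{c1}. For $\theta>1$, take $\sigma\le\theta-1$ in Theorem \ref{t2}(i). On $M\times\R^{n-4}$, extend $a$ by the Euclidean metric and extend $u$ to be constant along $\R^{n-4}$. This leaves $|a-g|$ unchanged and gives a nonconstant bounded solution. A scale-invariant Harnack inequality would force this solution to be constant, so that inequality fails as well.
\end{proof}

\end{document}
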